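\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\al}{\alpha}
\newcommand{\SL}{\mathrm{SL}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Light Cones of Analytic Quasi-Periodic XY Chains]{Ballistic or Anomalous: The Light Cones of Analytic Quasi-Periodic XY Chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

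\begin{abstract}
We prove a dichotomy for the isotropic XY chain in an arbitrary real-analytic one-frequency magnetic field. Either the one-body operator has absolutely continuous spectrum and the light cone is linear, or the chain obeys a Lieb-Robinson bound with light cone $|x|\lesssim|t|^\al$ for some $\al<1$. This holds uniformly in the phase, for an explicit full-measure set of frequencies. For frequencies of bounded type, the three possibilities $\al=1$, $0<\al<1$ and $\al=0$ for the optimal exponent match the three regimes of Avila's global theory. In particular, every non-constant analytic field then has a coupling strength at which $0<\al<1$.

The key result is a growth gap for analytic $\SL(2,\R)$ cocycles homotopic to a constant: if the acceleration is non-zero, the cocycle grows at least like a power along every orbit. It also shows that the critical energies of any analytic one-frequency Schr\"odinger operator with such a frequency form a set of Hausdorff dimension less than one.
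\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The theorem of Lieb and Robinson \cite{LR} confines the influence of a local observable in a quantum spin system to a cone $|x|\le v|t|$, up to exponentially small errors. Such Lieb-Robinson (LR) bounds underlie the proofs of exponential clustering and of the one-dimensional area law \cite{HK,NS,Ha}. They hold for all local Hamiltonians, and so they cannot detect whether a given medium slows propagation down.

A random field can stop propagation in the XY chain altogether \cite{HSS}. Damanik, Lemm, Lukic and Yessen \cite{DLLY,DLLY2} found an intermediate behavior in the Fibonacci field, namely a cone $|x|\lesssim|t|^\al$ with $0<\al<1$. They attribute it to the position of quasi-periodic fields between periodic and random ones. Their argument, however, rests on the Fibonacci trace map, and it leaves open which quasi-periodic fields produce such a cone.

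Here we answer this question for analytic fields with one frequency. Avila \cite{Av1} divides the spectrum of the one-body operator into subcritical, critical and supercritical energies. Subcritical energies carry ballistic motion, and supercritical ones carry no power-law transport. The difficulty lies at the critical energies, where the Lyapunov exponent vanishes and KAM theory does not apply. We show that transport there is always slower than ballistic by a power. No self-duality, exact renormalization or bound on the acceleration is assumed.

\section{Main Results}

\subsection{The Quasi-Periodic XY Chain}
Let $\T=\R/\Z$, let $f:\T\to\R$ be real-analytic, and let $\om$ be irrational. For a phase $\theta\in\T$, put $V_j=f(\theta+j\om)$. On $(\C^2)^{\otimes N}$ we consider
\[
H_N^{XY}=-\sum_{j=1}^{N-1}\big(\sigma_j^x\sigma_{j+1}^x+\sigma_j^y\sigma_{j+1}^y\big)+\sum_{j=1}^NV_j\sigma_j^z,
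\qquad
\tau_t^N(A)=e^{itH_N^{XY}}Ae^{-itH_N^{XY}}.
\]
We write $\mathcal A_I$ for the algebra of observables supported in $I$. The one-body operator is
\[
(H_\theta u)(j)=u(j+1)+u(j-1)+V_ju(j),\qquad u\in\ell^2(\Z).
\]
Its spectrum $\Sigma$ and its absolutely continuous spectrum do not depend on $\theta$.

Let $q_0=1,q_1,q_2,\dots$ be the continued fraction denominators of $\om$. We work with the set of frequencies
\[
\mathcal F=\Big\{\om\notin\mathbb Q:\ \Lambda(\om):=\limsup_{r\to\infty}q_r^{1/r}<\infty\Big\}.
\]
By the Khinchin-L\'evy theorem, $\Lambda$ equals a finite constant almost everywhere. The set $\mathcal F$ also contains every $\om$ of \emph{bounded type} (that is, $\sup_r q_{r+1}/q_r<\infty$), such as the golden mean. Since $q_{r+2}\ge2q_r$, every $\om\in\mathcal F$ satisfies $q_{r+1}\le Cq_r^C$ and is therefore Diophantine.

An analytic map $T:\T\to\SL(2,\C)$ defines a \emph{cocycle}, with iterates $T_0=1$ and $T_n(\theta)=T(\theta+(n-1)\om)\cdots T(\theta)$. For small $|y|$, set
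\[
L(T,y)=\lim_{n\to\infty}\frac1n\int_\T\log\|T_n(\theta+iy)\|\,d\theta .
\]
The limit is also an infimum. Suppose that $T$ is real on $\T$. Avila \cite{Av1} proved that the even convex function $L(T,\cdot)$ has all its slopes in $2\pi\Z$. Its right slope at $0$, divided by $2\pi$, is the \emph{acceleration}, and $T$ is called \emph{regular} if the acceleration vanishes. Consequently,
\begin{equation}\label{eq:criterion}
L(T,y)<2\pi y\ \text{ for some }y>0\quad\Longrightarrow\quad T\text{ is regular}.
\end{equation}

The equation $H_\theta u=zu$ corresponds to the cocycle
\[
T^z(\theta)=\begin{pmatrix}z-f(\theta)&-1\\1&0\end{pmatrix},\qquad
\begin{pmatrix}u(n)\\u(n-1)\end{pmatrix}=T_n^z(\theta)\begin{pmatrix}u(0)\\u(-1)\end{pmatrix},
\]
and we abbreviate $L(z)=L(T^z,0)$. An energy $E\in\Sigma$ is \emph{supercritical} if $L(E)>0$, \emph{subcritical} if $L(T^E,y)=0$ for all small $y$, and \emph{critical} otherwise. We use three known facts.
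\begin{itemize}
\item[(F1)] For $E\in\Sigma$, the cocycle $T^E$ is regular if and only if $E$ is subcritical \cite{Av1}.
\item[(F2)] If $\om$ is Diophantine and there is a subcritical energy, then $H_\theta$ has absolutely continuous spectrum. This follows from the almost reducibility theorem \cite{Av2,Ge} together with \cite{El,AJ1}.
\item[(F3)] The Lyapunov exponent $L(E)$ of the potential $\lambda f$ is jointly continuous in $(E,\lambda)$ \cite{BJ,JKS}.
\end{itemize}

The letters $C,c$ denote positive constants that may change from line to line. They never depend on $\theta$ or $N$.

\subsection{Anomalous Lieb-Robinson Bounds}

\begin{defn}\label{defn:LR}
Let $0<\al\le1$. We say that $LR(\al)$ holds if there are $C,v>0$ and $\mu_0\in(0,1]$ such that
\begin{equation}\label{eq:LR}
\|[\tau_t^N(A),B]\|\le C\|A\|\|B\|\exp\big(-\mu(j'-j)+v\mu^{1/\al}|t|\big)
\end{equation}
for all $0<\mu\le\mu_0$, $\theta\in\T$, $t\in\R$, $1\le j<j'\le N$, $A\in\mathcal A_{[1,j]}$ and $B\in\mathcal A_{[j',N]}$. The \emph{light cone exponent} is
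\[
\al_*=\inf\{\al:\ LR(\al)\text{ holds}\}.
\]
\end{defn}

The usual LR bound is $LR(1)$, and it always holds. For large $|t|$, the choice $\mu=|t|^{-\al}$ turns the exponential in \eqref{eq:LR} into $Ce^{-(j'-j)/|t|^\al}$. The tail in \eqref{eq:LR} differs from the one in \cite{DLLY}; Section~\ref{sect:remark} explains why it has to.

\begin{thm}[First main result]\label{thm:1}
Let $\om\in\mathcal F$ and let $f$ be real-analytic. If $\Sigma$ contains no subcritical energy, then $\al_*<1$. If all energies in $\Sigma$ are supercritical, then $\al_*=0$.
\end{thm}

\begin{rmk}\label{rmk:uniform}
The bound on $\al_*$ given by the proof depends on $\om$ only through $\Lambda(\om)$. For a trigonometric polynomial $f$, it depends on $f$ only through the degree. Thus, for each $d$ there is $\al_d<1$ such that, for almost every $\om$, no field of degree at most $d$ has $\al_*\in(\al_d,1)$.
\end{rmk}

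The second main result goes in the opposite direction.

\begin{thm}[Second main result]\label{thm:2}
Let $\om\in\mathcal F$ and let $f$ be real-analytic. If $H_\theta$ has absolutely continuous spectrum, then $\al_*=1$. If $\om$ is of bounded type and $\Sigma$ contains a critical energy, then $\al_*>0$.
\end{thm}

Together with (F2), the two theorems give the following classification.

\begin{cor}\label{cor:class}
For $\om\in\mathcal F$, the bound $LR(\al)$ holds for some $\al<1$ if and only if $H_\theta$ has no absolutely continuous spectrum. For $\om$ of bounded type,
\begin{align*}
\al_*=1&\iff\Sigma\text{ contains a subcritical energy},\\
0<\al_*<1&\iff\Sigma\text{ contains a critical energy and no subcritical one},\\
\al_*=0&\iff\text{all energies in }\Sigma\text{ are supercritical}.
\end{align*}
\end{cor}

\subsection{Discussion}
The two outer cases were understood before. Ballistic transport for quasi-periodic operators and XY chains with absolutely continuous spectrum is studied in \cite{Ka,ZZ}. The vanishing of transport exponents for positive Lyapunov exponent goes back to \cite{DT07}; see also \cite{JM}. We include these cases because they take only a few lines in our setting.

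The main point is the first assertion of Theorem~\ref{thm:1} in the presence of critical energies. The best-known example is the critical almost Mathieu operator, $f(\theta)=2\cos2\pi\theta$, whose entire spectrum is critical \cite{Av1}. Lower bounds on its phase-averaged transport appear in \cite{BGS}. We know of no published upper bound with an exponent less than one, even for this example. The middle case of Corollary~\ref{cor:class} is not tied to the cosine, as the next statement shows.

\begin{prop}\label{prop:transition}
Let $\om$ be of bounded type and let $f$ be analytic and non-constant. Let $\lambda_c$ be the supremum of the couplings $\lambda\ge0$ for which the potential $\lambda f$ has absolutely continuous spectrum. Then $0<\lambda_c<\infty$, and the chain with field $\lambda_cf$ has $0<\al_*<1$.
\end{prop}

\begin{proof}
By Corollary~\ref{cor:class}, $\lambda_c=\sup U$, where $U$ is the set of $\lambda\geq 0$ with a subcritical energy. Clearly $0\in U$. The hypothesis of \eqref{eq:criterion} is an open condition on $(E,\lambda)$ by upper semicontinuity, and $\Sigma$ varies continuously with $\lambda$. Hence $U$ is open by (F1). The set $U'$ of couplings with only supercritical energies is open by (F3). It is disjoint from $U$ and contains all large $\lambda$ by \cite{SS}. So $0<\lambda_c<\infty$ and $\lambda_c\notin U\cup U'$.
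\end{proof}

\subsection{Consequences for the One-Body Operator}
The proof also gives the following. Parts (i) and (ii) hold whether or not subcritical energies are present, so they apply to mobility edges.

\begin{cor}\label{cor:onebody}
Let $\om\in\mathcal F$ and let $f$ be real-analytic. There are $c,\delta>0$ such that the following hold with $\beta=1/(1+\delta)$.
\begin{itemize}
\item[(i)] For every critical energy $E$ and all $\theta\in\T$, $n\ge1$ and $0<\eps\le1$,
\[
\frac1n\sum_{j=0}^{n-1}\|T_j^E(\theta)\|^2\ge cn^\delta,\qquad L(E+i\eps)\ge c\eps^\beta .
\]
\item[(ii)] The set of critical energies has Hausdorff dimension at most $\beta<1$.
\item[(iii)] If there is no absolutely continuous spectrum, then for all $\al>\beta$ and $p>0$,
\[
\sup_\theta\sum_{n\in\Z}|n|^p\,|\langle\delta_n,e^{-itH_\theta}\delta_0\rangle|^2\le C_{\al,p}\,t^{\al p},\qquad t\ge1.
\]
\end{itemize}
\end{cor}

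For general $f$, the critical set was known to have Lebesgue measure zero \cite{AK,AFK}. For the almost Mathieu operator, the better bound $1/2$ on its dimension is proved in \cite{BJK}, using a change of gauge special to that model.

\section{The Relation to One-Body Dynamics}

\subsection{Free Fermions}
Let $H_N$ be the restriction of $H_\theta$ to $[1,N]$. Put $a_j=\frac12(\sigma^x_j-i\sigma^y_j)$ and $c_j=\sigma_1^z\cdots\sigma_{j-1}^za_j$. The $c_j$ satisfy the canonical anticommutation relations, and by \cite{LSM,HSS},
\begin{equation}\label{eq:free}
\tau_t^N(c_j)=\sum_{k=1}^N(e^{-2itH_N})_{j,k}\,c_k .
\end{equation}
The first inequality below is a variant of an estimate in \cite{HSS}. The second is Lemma~4.1 of \cite{DLLY}.

\begin{lm}\label{lm:JW}
For $A\in\mathcal A_{[1,j]}$, $B\in\mathcal A_{[j',N]}$ and $j<j'$,
\begin{align}
\|[\tau_t^N(A),B]\|&\le8\|A\|\|B\|\sum_{l\le j}\sum_{k\ge j'}|(e^{-2itH_N})_{l,k}|,\label{eq:JWupper}\\
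\|[\tau_t^N(a_1),a_{j'}^*]\|&\ge|(e^{-2itH_N})_{1,j'}|.\label{eq:JWlower}
\end{align}
\end{lm}

\begin{proof}
The algebra $\mathcal A_{[1,j]}$ is generated by the anticommuting self-adjoint unitaries $c_l+c_l^*$ and $i(c_l-c_l^*)$, $l\le j$. Call them $\gamma_1,\dots,\gamma_{2j}$. The maps $X\mapsto\frac12(X+\gamma_iX\gamma_i)$ are commuting contractions. Applying all of them to $X=\tau_{-t}^N(B)$ gives an operator that commutes with $A$ and lies within $\frac12\sum_i\|[\gamma_i,X]\|$ of $X$. Hence $\|[A,X]\|\le\|A\|\sum_i\|[\tau_t^N(\gamma_i),B]\|$. Now \eqref{eq:JWupper} follows from \eqref{eq:free}, because $c_k$ and $c_k^*$ commute with $B$ for $k<j'$.

For \eqref{eq:JWlower}, let $\psi$ be the state with all spins up. Then $[c_k,a_{j'}^*]\psi=-\delta_{k,j'}\psi$, and $a_1=c_1$.
\end{proof}

\subsection{From the Green's Function to LR Bounds}
Write $G(j,k;z)=\langle\delta_j,(H_\theta-z)^{-1}\delta_k\rangle$ and $K=\|f\|_\infty+3$. It suffices to control $G$ directly above the spectrum.

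\begin{lm}\label{lm:GtoLR}
Let $0<\beta<1$. Suppose that for all $\theta,j,k$,
\begin{equation}\label{eq:Ghyp}
|G(j,k;E+i\eps)|\le C\eps^{-1}e^{-c\eps^\beta|j-k|},\qquad E\in\Sigma,\quad0<\eps\le4K.
\end{equation}
Then $LR(\al)$ and the moment bound in Corollary~\ref{cor:onebody}(iii) hold for all $\al\in(\beta,1]$.
\end{lm}

\begin{proof}
\emph{Step 1: Energies in gaps.} Let $|z|\le K+1$ and $d=\dist(z,\Sigma)>0$, so that $d\le2K$. We claim that
\begin{equation}\label{eq:Gall}
|G(j,k;z)|\le Cd^{-1}e^{-cd^\beta|j-k|}.
\end{equation}
We may assume $\Im z\ge0$. Choose $E\in\Sigma$ with $|z-E|=d$, and consider the connected domain
\[
\{\zeta:|\zeta-z|<d/2\}\ \cup\ \{\zeta:|\Re\zeta-E|<2d,\ d/4<\Im\zeta<3d\}.
\]
On this domain $G(j,k;\cdot)$ is holomorphic and bounded by $4/d$. On the segment $E+i[d,2d]$ it obeys \eqref{eq:Ghyp}. The harmonic measure of this segment, seen from $z$, is bounded below by an absolute constant. The two-constants theorem gives \eqref{eq:Gall}.

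\emph{Step 2: Finite volume.} Let $0<\eps\le1$ and let $\Gamma$ be the boundary of the rectangle with corners $\pm K\pm i\eps$. For $z\in\Gamma$, the resolvent of every restriction of $H_\theta$ has norm at most $1/\eps$. Let $G_I$ be the Green's function of the restriction to $I$, and $G_N=G_{[1,N]}$. For $1\le j<k\le N$ and $m=\lfloor(j+k)/2\rfloor$, the resolvent identity gives
\begin{align*}
G_N(j,k)&=-G_N(j,m)\,G_{[m+1,N]}(m+1,k),\\
G_N(j,m)&=G(j,m)+G_N(j,1)G(0,m)+G_N(j,N)G(N+1,m).
\end{align*}
The sites $j$, $0$ and $N+1$ are at distance at least $(k-j-1)/2$ from $m$. So \eqref{eq:Gall} yields $|G_N(j,k;z)|\le C\eps^{-3}e^{-c\eps^\beta(k-j)}$ on $\Gamma$. Integrating against $e^{-itz}$ over $\Gamma$, as in \cite{DT08}, we obtain
\begin{equation}\label{eq:prop}
|(e^{-itH_N})_{j,k}|\le C\eps^{-3}e^{\eps|t|-c\eps^\beta|k-j|}.
\end{equation}
The same bound holds for $H_\theta$, directly from \eqref{eq:Gall}. Using it with $\eps=1/t$ for $|n|>t^\al$ gives the moment bound.

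\emph{Step 3: The prefactor.} Put $x=j'-j$. By \eqref{eq:JWupper} and \eqref{eq:prop},
\[
\|[\tau_t^N(A),B]\|\le C\|A\|\|B\|\,\eps^{-5}e^{2\eps|t|-c\eps^\beta x}.
\]
Take $\eps=\mu^{1/\al}$, with $\mu$ so small that $c\eps^\beta\ge2\mu$. If $\mu x\le1$, then \eqref{eq:LR} is trivial. Otherwise
\[
\eps^{-5}e^{-c\eps^\beta x}\le\eps^{-5}e^{-c\eps^{\beta-\al}/2}e^{-\mu x}\le Ce^{-\mu x}.\qedhere
\]
\end{proof}

\section{Proof of the Second Main Result}

Both lower bounds on $\al_*$ pass through the Lyapunov exponent at complex energies. We will use the following remark twice. Suppose that for every $\theta$ some non-zero solution of $H_\theta u=zu$ is $O(e^{-\mu n})$ as $n\to+\infty$. Then $L(z)\ge\mu$, because $\|T_n^z\|=\|(T_n^z)^{-1}\|$ and $\frac1n\log\|T^z_n(\theta)\|\to L(z)$ almost everywhere.

\begin{lm}\label{lm:LRtoL}
If $LR(\al)$ holds, then $L(E+i\eps)\ge(\eps/v)^\al$ for all $E\in\R$ and all small $\eps>0$.
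\end{lm}

\begin{proof}
Let $H^+$ be the restriction of $H_\theta$ to $[1,\infty)$. Letting $N\to\infty$ in \eqref{eq:JWlower} gives
\[
|(e^{-itH^+})_{1,n}|\le C\exp\big(-\mu n+v\mu^{1/\al}|t|/2\big).
\]
Take $z=E+i\eps$ with $\eps=v\mu^{1/\al}$. Then
\begin{equation}\label{eq:laplace}
\big|\big((H^+-z)^{-1}\big)_{1,n}\big|\le\int_0^\infty e^{-\eps t}|(e^{-itH^+})_{1,n}|\,dt\le C\eps^{-1}e^{-\mu n}.
\end{equation}
As a function of $n\ge1$, this matrix element is the restriction of a non-zero solution. Hence $L(z)\ge\mu$.
\end{proof}

\begin{lm}\label{lm:dim}
Let $0<\beta<1$. The set of $E\in\R$ with $L(E)=0$ and $\limsup_{\eps\downarrow0}\eps^{-\beta}L(E+i\eps)>0$ has Hausdorff dimension at most $\beta$.
\end{lm}

\begin{proof}
Let $\nu$ be the density of states measure. By the Thouless formula,
\[
L(E+i\eps)-L(E)=\int_0^\infty\nu([E-r,E+r])\,\frac{\eps^2\,dr}{r(r^2+\eps^2)}.
\]
If $\nu([E-r,E+r])=o(r^\beta)$, the right-hand side is $o(\eps^\beta)$. So $\nu$ has positive upper $\beta$-density at each point of the set. Such a set has $\sigma$-finite $\beta$-dimensional Hausdorff measure \cite[Theorem 6.9]{Ma}.
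\end{proof}

The next statement is proved in Section~\ref{sect:poly}.

\begin{prop}\label{prop:poly}
Let $\om$ be of bounded type and let $T:\T\to\SL(2,\R)$ be analytic with $L(T,0)=0$. Then there are $C,p$ such that $\|T_n(\theta)\|\le Cn^p$ for all $n\ge1$ and $\theta\in\T$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:2}]
If $LR(\al)$ holds with $\al<1$, then $\{E:L(E)=0\}$ has Lebesgue measure zero by Lemmas~\ref{lm:LRtoL} and~\ref{lm:dim}. By the Ishii-Pastur theorem, there is then no absolutely continuous spectrum.

Now let $\om$ be of bounded type and let $E$ be critical. Proposition~\ref{prop:poly} gives $\|T_j^E\|\le P:=Cn^p$ for $0\le j\le n$. Put $\eps=1/(nP)$. Expanding the product in powers of $\eps$, we find $\|T_n^{E+i\eps}\|\le P(1+\eps P)^n\le eP$. Thus $L(E+i\eps)\le n^{-1}\log(eP)$. Comparing with Lemma~\ref{lm:LRtoL} as $n\to\infty$ gives $\al_*\ge1/(p+1)$.
\end{proof}

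\section{Proof of the First Main Result}

\subsection{A Superadditive Crossing Time}
Let $T:\T\to\SL(2,\C)$ be analytic and let $J=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. For a finite interval $I$ of non-negative integers, let $R_I(\theta)$ be the $2|I|\times2$ matrix obtained by stacking the matrices $T_j(\theta)$, $j\in I$. Define
\[
W_{I,I'}=R_IJR_{I'}^\top,\qquad\rho_I=\sqrt{\det R_I^*R_I},\qquad\rho_n=\rho_{[0,n)},\qquad\rho_0=0,
\]
where $\top$ denotes the transpose, and
\[
s(n)=\min_{\theta\in\T}\rho_n(\theta),\qquad S(n)=\max_{\theta\in\T}\rho_n(\theta).
\]
Gram determinants of this kind come from the subordinacy theory of Jitomirskaya and Last \cite{JL}; see in particular \cite{AJ2}. One may think of $\rho_n$ as the time needed to cross $n$ sites.

If $R_I$ has columns $x,y$, then $W_{I,I}=yx^\top-xy^\top$. Neither $W_{I,I}$ nor $\rho_I$ changes when $R_I$ is multiplied on the right by an element of $\SL(2,\C)$, so we may take $x\perp y$. It follows that $W_{I,I}$ has rank two, with both singular values equal to $\rho_I$. Its blocks are $T_jJT_k^\top=T_jT_k^{-1}J$. Therefore, for real or complex $\theta$,
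\begin{equation}\label{eq:rho}
\rho_I=\|W_{I,I}\|,\qquad2\rho_I^2=\sum_{j,k\in I}\|T_jT_k^{-1}\|_{HS}^2,\qquad\|T_{n-1}\|\le\rho_n\le\sum_{j<n}\|T_j\|^2 .
\end{equation}
The last inequality is $\sqrt{\det}\le\frac12\tr$. The identity $R_{I+l}(\theta)=R_I(\theta+l\om)T_l(\theta)$ gives $\rho_{I+l}(\theta)=\rho_I(\theta+l\om)$. Minkowski's determinant inequality for positive $2\times2$ matrices then gives
\begin{equation}\label{eq:super}
\rho_{n+m}(\theta)\ge\rho_n(\theta)+\rho_m(\theta+n\om).
\end{equation}
In particular, $\rho_n\ge n$ and $s$ is superadditive.

We say that $T$ has \emph{type} $b\ge1$ if it is holomorphic near the strip $|\Im\theta|\le1/b$ and satisfies there
\begin{equation}\label{eq:type}
\rho_n(\theta)\le S(n)\,e^{bn|\Im\theta|},\qquad n\ge1.
\end{equation}
Every analytic $T$ has a finite type. Indeed, suppose that $T$ is holomorphic near $|\Im\theta|\le h$, and choose $b\ge\max(1,1/h)$ with $\|T\|\le e^{bh}$ on this strip. Then $\rho_n\le ne^{bhn}\le S(n)e^{bhn}$ there, and the three lines theorem for $W_{I,I}$ gives \eqref{eq:type}. If the entries of $T$ are trigonometric polynomials of degree at most $d$, with $d\ge1$, then $b=2\pi d$ works by the maximum principle. In particular, the cocycles $T^E$, $E\in\Sigma$, have a common type.

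By \eqref{eq:type} and Cauchy's estimate, $\rho_n$ is Lipschitz on $\T$ with constant $3bnS(n)$. If $q$ is a denominator of $\om$, every point of $\T$ lies within $2/q$ of one of the points $\theta+l\om$, $0\le l<q$. Hence
\begin{equation}\label{eq:sample}
\max_{0\le l<q}\rho_n(\theta+l\om)\ge\Big(1-\frac{6bn}q\Big)S(n)\qquad\text{for all }\theta\in\T.
\end{equation}
With \eqref{eq:super}, this gives
\begin{equation}\label{eq:sS}
s(n+q)\ge\tfrac12S(n)\qquad\text{if }q\ge12bn.
\end{equation}

For $T=T^E$ we write $s_E(n)$ and $S_E(n)$. The quantity $s_E$ controls decay at complex energies.

\begin{lm}\label{lm:decay}
Let $E\in\R$ and $\eps>0$, and let $u\neq0$ be a solution of $H_\theta u=(E+i\eps)u$ that is square summable at $+\infty$. Then for all $l\in\Z$ and $n\ge1$,
\[
\sum_{j>l+n}|u(j)|^2\le\frac1{1+\eps^2s_E(n)^2}\sum_{j\ge l}|u(j)|^2 .
\]
\end{lm}

\begin{proof}
By a shift of $\theta$ we may take $l=0$. Let $w$ be the solution with $w(-1)=0$ whose Wronskian with $u$ has modulus one. Put
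\[
X=\sum_{j=0}^n|u(j)|^2,\qquad Y=\sum_{j>n}|u(j)|^2,\qquad Z=\sum_{j=0}^n|w(j)|^2.
\]
Green's formula gives $\Im\big(w(n+1)\overline{w(n)}\big)=\eps Z$ and $\Im\big(u(n+1)\overline{u(n)}\big)=-\eps Y$. Therefore
\[
1=|u(n)w(n)|\,\Big|\frac{w(n+1)}{w(n)}-\frac{u(n+1)}{u(n)}\Big|
\ge\eps Z\frac{|u(n)|}{|w(n)|}+\eps Y\frac{|w(n)|}{|u(n)|}\ge2\eps\sqrt{YZ}.
\]
Let $\rho$ be the value of $\rho_{[1,n]}(\theta)$ for the cocycle $T^{E+i\eps}$. Computing the Gram determinant in the basis $u,w$ gives $\rho^2\le4XZ\le X/(\eps^2Y)$.

Each entry of $T^z_j(T^z_k)^{-1}$ is either constant or, up to sign, the characteristic polynomial of a restriction of $H_\theta$. These polynomials have only real zeros, so their moduli at $E+i\eps$ are at least their moduli at $E$. By \eqref{eq:rho}, $\rho\ge s_E(n)$. Thus $X\ge\eps^2s_E(n)^2Y$, as claimed.
\end{proof}

\subsection{Key Result: A Growth Gap for Analytic Cocycles}

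\begin{thm}[Key result]\label{thm:key}
Let $\om\in\mathcal F$ and $b\ge1$. There are $\delta=\delta(b,\Lambda(\om))>0$ and $c=c(b,\om)>0$ with the following property. If $T:\T\to\SL(2,\R)$ has type $b$, is homotopic to a constant, and is not regular, then
\[
s(n)\ge cn^{1+\delta}\qquad\text{for all }n\ge1.
\]
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:1} and Corollary~\ref{cor:onebody}]
Suppose that $s_E(n)\ge cn^{1/\beta}$ for all $n$. Given $0<\eps\le4K$, there is $n\le C\eps^{-\beta}$ with $\eps s_E(n)\ge1$. By Lemma~\ref{lm:decay}, the tail sums of $|u|^2$ are at least halved every $n+1$ sites. For $k\ge j$, the function $k\mapsto G(j,k;E+i\eps)$ is a multiple of $u$, and its $\ell^2$ norm is at most $1/\eps$. Since $G$ is symmetric in $j$ and $k$, we conclude that
\begin{equation}\label{eq:conclusion}
|G(j,k;E+i\eps)|\le C\eps^{-1}e^{-c\eps^\beta|j-k|},\qquad L(E+i\eps)\ge c\eps^\beta.
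\end{equation}

Schr\"odinger cocycles are homotopic to a constant. By (F1) and Theorem~\ref{thm:key}, the bounds \eqref{eq:conclusion} therefore hold with $\beta=1/(1+\delta)$, uniformly over all $E\in\Sigma$ that are not subcritical. Together with \eqref{eq:rho}, this proves part (i) of the corollary. Part (ii) follows from Lemma~\ref{lm:dim}. If there is no subcritical energy, Lemma~\ref{lm:GtoLR} gives $\al_*\le\beta<1$ and the moment bound. By (F2), this proves part (iii). Remark~\ref{rmk:uniform} follows from the form of $\delta$.

Finally, suppose that all energies in $\Sigma$ are supercritical. By (F3), $L\ge\gamma>0$ on $\Sigma$, so $S_E(n)\ge e^{\gamma(n-1)}$. The smallest denominator $q\ge12bn$ is at most $Cn^C$. By \eqref{eq:sS}, $s_E(n)$ grows faster than any power, uniformly in $E\in\Sigma$. Hence \eqref{eq:conclusion} holds for every $\beta\in(0,1)$, and $\al_*=0$.
\end{proof}

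It remains to prove Theorem~\ref{thm:key} and Proposition~\ref{prop:poly}.

\section{Proof of the Key Result}

\subsection{Strategy of Proof}
The ratio $s(n)/n$ is non-decreasing along powers of two. We will show that it gains a definite factor on a positive proportion of all scales. If it fails to gain over a bounded range of scales, then \eqref{eq:super} is almost an equality along one orbit, and \eqref{eq:sample} spreads this to all phases. The outcome is the following property.

\begin{defn}
The cocycle $T$ is \emph{$(n,\kappa)$-flat} if there is $\sigma>0$ such that
\[
|\rho_j(\theta)-\sigma j|\le\kappa\sigma n\qquad\text{for all }\theta\in\T\text{ and }0\le j\le2n.
\]
\end{defn}

We rule out flatness in two steps.
\begin{itemize}
\item[(a)] Near equality in Minkowski's inequality makes the Gram matrices of nearby blocks almost proportional. This allows us to conjugate the first $n$ iterates of $T$ close to rotations, with bounds on a strip of width $y\approx1/n$.
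\item[(b)] A cocycle that is this close to rotations and has degree zero satisfies $L(T,y/4)\ll y$. By \eqref{eq:criterion}, it is regular.
\end{itemize}

The closest earlier argument is the renormalization of Avila and Krikorian \cite{AK}, which brings cocycles with bounded orbits close to rotations. It requires a bound on the transfer matrices that is uniform over scales. We have no such bound, since $\sigma$ may be as large as a power of $n$. We therefore never estimate the conjugacy itself. All estimates are made on the matrices $W_{I,I'}/(\sigma n)$, which are bounded independently of $\sigma$.

In the next two subsections, $T:\T\to\SL(2,\R)$ has type $b$, and $C,C_0,c_0$ are \emph{absolute} constants.

\subsection{Conjugating a Flat Cocycle}

\begin{lm}\label{lm:conj}
There are $C_0\ge2$ and $0<c_0\le\frac14$ with the following property. Let $T$ be $(n,\kappa)$-flat with $\kappa\le1/100$, and put $y=c_0/(bn)$. Then there is a holomorphic $1$-periodic map $Q:\{|\Im\theta|\le y\}\to\SL(2,\C)$, real on $\T$, such that the matrices
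\[
\tilde T_k(\theta)=Q(\theta+k\om)\,T_k(\theta)\,Q(\theta)^{-1}
\]
satisfy, for $0\le k\le n$,
\begin{equation}\label{eq:conj}
\sup_{|\Im\theta|\le y}\|\tilde T_k(\theta)\|\le C_0,\qquad\sup_{\theta\in\T}\|\tilde T_k(\theta)\|\le1+C_0\sqrt\kappa .
\end{equation}
\end{lm}

\begin{proof}
For an interval $I'$, write $\Omega_{I'}=R_{I'}^\top R_{I'}$. This matrix is holomorphic in $\theta$ and positive definite on $\T$. Let $I=[0,n)$, and abbreviate $R=R_I$, $\Omega=\Omega_I$, $W=W_{I,I}$ and $D=\det\Omega$.

\emph{Step 1: A bounded projection.} For $0\le k\le n$, the matrix $W_{I+k,I}$ is a submatrix of $W_{[0,2n),[0,2n)}$. By \eqref{eq:type} and flatness,
\begin{equation}\label{eq:Wbound}
\|W_{I+k,I}(\theta)\|\le C\sigma n\qquad\text{for }|\Im\theta|\le1/(bn).
\end{equation}
Since $\Omega$ is symmetric, $J\Omega J=-\operatorname{adj}\Omega$. Hence $W^2=-R(\operatorname{adj}\Omega)R^\top$ and $\tr W^2=-2D$. As $W$ has rank two, $|D|\le C(\sigma n)^2$ on the strip in \eqref{eq:Wbound}. On $\T$ we have $D=\rho_n^2\ge(\sigma n)^2/4$. By Cauchy's estimate, we can choose $c_0$ so that
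\[
\Re D\ge(\sigma n)^2/8\qquad\text{for }|\Im\theta|\le2y.
\]
On this strip let $r=D^{1/4}$ be the principal root, and put
\[
\Pi=R\,\Omega^{-1}R^\top=-W^2/D.
\]
Then $\Pi$ is a holomorphic periodic projection onto the range of $R$, with $\Pi^\top=\Pi$ and $\|\Pi\|\le C$. It is real on $\T$. By Cauchy's estimate, $\|\Pi'\|\le C/y$ for $|\Im\theta|\le y$.

\emph{Step 2: A bounded frame.} Let $F(0)$ be a real $2n\times2$ matrix whose columns form an orthonormal basis of the range of $R(0)$, oriented so that $\det(F^\top R)>0$ at $\theta=0$. Extend $F$ by Kato's parallel transport \cite[Section II.4.2]{Kato},
\[
F'=[\Pi',\Pi]\,F.
\]
The fundamental solution of this equation conjugates $\Pi(0)$ to $\Pi(\theta)$. It is complex orthogonal because $[\Pi',\Pi]$ is antisymmetric. Thus
\begin{equation}\label{eq:frame}
F^\top F=1,\qquad FF^\top=\Pi.
\end{equation}
For real $\theta$, the matrix $F$ is real and has norm one. Gronwall's inequality in the imaginary direction gives $\|F\|\le C$ for $|\Im\theta|\le y$. By \eqref{eq:frame}, $(F^\top R)^\top(F^\top R)=\Omega$, so $\det(F^\top R)=r^2$ by continuity.

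The frames $F(0)$ and $F(1)$ span the same plane and have the same orientation. Hence $F(\theta+1)=F(\theta)e^{\gamma J}$ for some $\gamma\in[-\pi,\pi]$. Replacing $F(\theta)$ by $F(\theta)e^{-\gamma\theta J}$ makes $F$ periodic and preserves \eqref{eq:frame}, the reality and boundedness of $F$, and the value of $\det(F^\top R)$.

\emph{Step 3: The bound in the strip.} Put $Q=r^{-1}F^\top R$. Then $\det Q=1$ and $R=rFQ$. Since $JQ^\top=Q^{-1}J$,
\begin{align*}
W_{I+k,I}(\theta)&=R(\theta+k\om)\,T_k(\theta)\,J\,R(\theta)^\top\\
&=r(\theta+k\om)\,r(\theta)\,F(\theta+k\om)\,\tilde T_k(\theta)\,J\,F(\theta)^\top .
\end{align*}
Multiply by $F(\theta+k\om)^\top$ on the left and by $F(\theta)$ on the right. The first bound in \eqref{eq:conj} now follows from \eqref{eq:Wbound} and $|r|^2\ge\sigma n/3$.

\emph{Step 4: The bound on $\T$.} Let $\theta$ be real and $0\le k\le n$. Put $Z=\Omega_{[0,2n)}$, and let $0<x_1\le x_2<1$ be the eigenvalues of $Z^{-1}\Omega_{I+k}$. We have $Z-\Omega_{I+k}=\Omega_{[0,k)}+\Omega_{[k+n,2n)}$. Flatness and Minkowski's inequality give
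\[
\sqrt{x_1x_2}\ge\frac{1-\kappa}{2+\kappa},\qquad\sqrt{(1-x_1)(1-x_2)}\ge\frac{1-2\kappa}{2+\kappa}.
\]
Therefore
\[
\tfrac12\big(\sqrt{x_2}-\sqrt{x_1}\big)^2\le1-\sqrt{x_1x_2}-\sqrt{(1-x_1)(1-x_2)}\le2\kappa,
\]
and so $x_2/x_1\le1+C\sqrt\kappa$. This says that the quadratic forms $\Omega_{I+k}/\rho_{I+k}$ and $Z/\rho_{2n}$ agree up to a factor $1+C\sqrt\kappa$. Using this for $k$ and for $0$, we see that the same is true of the forms
\[
\Omega_{I+k}/\rho_{I+k}=Q^\top\tilde T_k^\top\tilde T_kQ\qquad\text{and}\qquad\Omega_I/\rho_I=Q^\top Q.
\]
This is the second bound in \eqref{eq:conj}.
\end{proof}

\subsection{Flatness at One Scale Implies Regularity}

\begin{prop}\label{prop:rigid}
For every $b\ge1$ there are an integer $M\ge2$ and $\kappa\in(0,1/100]$ with the following property. Let $T$ have type $b$ and be homotopic to a constant. Suppose that $T$ is $(n,\kappa)$-flat and that $\om$ has a denominator $q$ with $Mn\le q\le2Mn$. Then $T$ is regular.
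\end{prop}

\begin{proof}
We will choose $M$ at the end, and $\kappa$ will depend only on $M$. Let $y$ and $\tilde T$ be as in Lemma~\ref{lm:conj}, and put $\ell=M^2n$. In the fixed orthonormal basis of $\C^2$ that diagonalizes rotations,
\[
\tilde T_k=\begin{pmatrix}\xi_k&\zeta_k\\ \zeta_k^\sharp&\xi_k^\sharp\end{pmatrix},\qquad\text{where }g^\sharp(\theta)=\overline{g(\bar\theta)}.
\]
On $\T$ we have $|\xi_k|^2=1+|\zeta_k|^2$ and $\|\tilde T_k\|=|\xi_k|+|\zeta_k|$.

\emph{Step 1: Reduction to the diagonal.} Let $0\le k\le2\ell$. By \eqref{eq:conj} and submultiplicativity, all entries of $\tilde T_k$ are bounded by $C_0^{\lceil k/n\rceil}$ for $|\Im\theta|\le y$. On $\T$ we have $|\zeta_k|\le(1+C_0\sqrt\kappa)^{2M^2}-1$. By the three lines theorem, we can choose $\kappa=\kappa(M)$ so small that
\[
|\zeta_k(\theta)|\le\tfrac1{10}C_0^{-2M^2}\qquad\text{for }|\Im\theta|\le y/2.
\]
From now on we work on this smaller strip. Since $\xi_k\xi_k^\sharp=1+\zeta_k\zeta_k^\sharp$, we have $|\xi_k|\ge\frac12C_0^{-\lceil k/n\rceil}$. Thus $u_k=\log|\xi_k|$ is harmonic, and
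\begin{equation}\label{eq:ubound}
|u_k|\le C(1+k/n).
\end{equation}
For $k+l\le2\ell$, the cocycle identity reads
\[
\xi_{k+l}(\theta)=\xi_k(\theta+l\om)\xi_l(\theta)+\zeta_k(\theta+l\om)\zeta_l^\sharp(\theta).
\]
The second term is at most $1/25$ of the first in modulus. Hence
\begin{equation}\label{eq:additive}
|u_{k+l}(\theta)-u_k(\theta+l\om)-u_l(\theta)|\le1.
\end{equation}

\emph{Step 2: The mean of $u_\ell$.} The loops $Q$ and $Q(\cdot+\ell\om)$ have the same degree, so $\tilde T_\ell:\T\to\SL(2,\R)$ is homotopic to a constant. Equivalently, $\xi_\ell$ has winding number zero. Hence $\log\xi_\ell$ is holomorphic and periodic, and $u_\ell$ has the same mean on every horizontal line. Evaluating on $\T$, we see that this mean lies in $[0,1]$.

\emph{Step 3: The oscillation of $u_\ell$.} Consider either of the lines $\Im\theta=\pm y/4$. Let $0\le l<q$, so that $\ell+l\le2\ell$. Splitting $u_{\ell+l}$ in both orders by \eqref{eq:additive}, and using \eqref{eq:ubound}, we get
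\[
|u_\ell(\theta+l\om)-u_\ell(\theta)|\le|u_l(\theta)|+|u_l(\theta+\ell\om)|+2\le CM.
\]
Every point of the line is within $2/q$ of one of the points $\theta+l\om$, modulo $1$. By \eqref{eq:ubound} and the gradient estimate for harmonic functions, $|\nabla u_\ell|\le CM^2/y$ on the line. So the oscillation of $u_\ell$ on the line is at most
\[
CM+\frac{CM^2}{qy}\le CbM.
\]

\emph{Step 4: Conclusion.} By Steps 2 and 3, $|u_\ell|\le CbM$ on both lines. Hence $\log\|\tilde T_\ell\|\le CbM$ on $\Im\theta=y/4$. Conjugation does not change the Lyapunov exponent, so
\[
L(T,y/4)\le\frac{CbM}\ell=\frac{Cb}{Mn}=\frac{Cb^2}{c_0M}\,y.
\]
If $M$ is a sufficiently large multiple of $b^2$, this is less than $2\pi\cdot y/4$. By \eqref{eq:criterion}, $T$ is regular.
\end{proof}

\subsection{Accumulating the Gains and Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:key}]
Let $M,\kappa$ be as in Proposition~\ref{prop:rigid}, and write $\sigma(n)=s(n)/n\ge1$. Fix an even integer $r_0$ with $2^{r_0/2}\ge128bM/\kappa$. Then
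\begin{equation}\label{eq:r0}
q_{r+r_0}\ge(128bM/\kappa)\,q_r\qquad\text{for all }r\ge0.
\end{equation}
For $r\ge r_0$, put $n_r=\lfloor q_r/M\rfloor$. Then $Mn_r\le q_r\le2Mn_r$ and $\kappa n_r\ge8$. Let $m_r^-$ be the largest power of two not exceeding $\kappa n_r/8$. Let $m_r^+$ be the smallest power of two that is at least $2q_{r+r_0}$.

\emph{Step 1: The gain at one scale.} We claim that
\begin{equation}\label{eq:gain}
\sigma(m_r^+)\ge(1+\eta_r)\,\sigma(m_r^-),\qquad\text{where }\eta_r=\frac{\kappa n_r}{4m_r^+}\ge\frac\kappa{32M}\,\frac{q_r}{q_{r+r_0}}.
\end{equation}
Suppose not. Drop the index $r$ from $n_r$, $m_r^\pm$ and $\eta_r$, and put $\sigma=\sigma(m^-)$. By \eqref{eq:super},
\begin{equation}\label{eq:flatlower}
\rho_j(\theta)\ge\lfloor j/m^-\rfloor\,s(m^-)\ge\sigma(j-m^-)\qquad\text{for all }j\ge0,\ \theta\in\T.
\end{equation}
By assumption, there is $\theta_*$ with $\rho_{m^+}(\theta_*)\le(1+\eta)\sigma m^+$. Let $0\le l<q_{r+r_0}$ and $1\le j\le2n$. Then $[l,l+j)\subset[0,m^+)$. We apply \eqref{eq:super}, and use \eqref{eq:flatlower} on the two remaining pieces of $[0,m^+)$. This gives
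\[
\rho_j(\theta_*+l\om)\le(1+\eta)\sigma m^+-\sigma(m^+-j-2m^-)\le\sigma(j+\kappa n/2).
\]
By \eqref{eq:r0}, $6bj/q_{r+r_0}\le\kappa/8$. So \eqref{eq:sample} yields
\[
S(j)\le\frac{\sigma(j+\kappa n/2)}{1-\kappa/8}\le\sigma(j+\kappa n).
\]
Together with \eqref{eq:flatlower}, this shows that $T$ is $(n,\kappa)$-flat. By Proposition~\ref{prop:rigid} with $q=q_r$, the cocycle $T$ is regular. This contradiction proves \eqref{eq:gain}.

\emph{Step 2: Multiplying the gains.} By \eqref{eq:r0},
\[
m_r^+\le4q_{r+r_0}\le\frac{\kappa\,q_{r+2r_0}}{32M}\le m^-_{r+2r_0}\le q_{r+2r_0}.
\]
Recall that $\sigma(\cdot)$ is non-decreasing along powers of two. Moreover, $\sigma(n)\ge\frac12\sigma(2^l)$ whenever $2^l\le n$. Put $Q_i=q_{2r_0i}$ and apply \eqref{eq:gain} with $r=2r_0i$ for $i=1,\dots,k$. We obtain
\[
\sigma(n)\ge\frac12\prod_{i=1}^k\Big(1+\frac\kappa{32M}\,\frac{Q_i}{Q_{i+1}}\Big)\qquad\text{for }n\ge Q_{k+1}.
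\]
Let $\Gamma=(\Lambda(\om)+1)^{4r_0}$. For $k\ge k_0(b,\om)$ we have $Q_{k+1}\le\Gamma^k$. Then at least half of the ratios $Q_{i+1}/Q_i$, $1\le i\le k$, are at most $\Gamma^2$. Hence
\[
\sigma(n)\ge\frac12\Big(1+\frac\kappa{32M\Gamma^2}\Big)^{k/2}\qquad\text{for }k\ge k_0,\ n\ge\Gamma^k.
\]
Since $\sigma(n)\ge1$ for all $n$, the theorem follows with
\[
\delta=\frac{\log\big(1+\kappa/(32M\Gamma^2)\big)}{2\log\Gamma}.\qedhere
\]
\end{proof}

\section{Proof of the Polynomial Upper Bound}\label{sect:poly}

We now prove Proposition~\ref{prop:poly}. As in \cite{GS,BJ}, we combine averaging of subharmonic functions with a multiplicative relation between scales. The Pl\"ucker identity takes the place of the avalanche principle. In this section, $\om$ is of bounded type, $L(T,0)=0$, and constants depend on $T$ and $\om$. For $n\ge1$, put
\[
v_n=\log\rho_n,\qquad\Phi(n)=\int_\T v_n\,d\theta,\qquad g(n)=\Phi(n+1)-\Phi(n)\ge0.
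\]

For matrices $X\ge0$ and $Y>0$, the ratio $\det(X+Y)/\det Y=\det(1+X^{1/2}Y^{-1}X^{1/2})$ is non-increasing in $Y$. Hence $\rho_{[0,n+1]}\,\rho_{[1,n]}\le\rho_{[0,n]}\,\rho_{[1,n+1]}$, and $g$ is non-increasing. By \eqref{eq:rho}, Kingman's theorem and dominated convergence, $\Phi(n)=o(n)$. Thus $g(n)$ decreases to $0$.

\begin{lm}\label{lm:conc}
For $n\ge2$ and $2n\le m\le4n$,
\[
\|v_m-\Phi(m)\|_{L^1(\T)}\le C\big(1+\sqrt{ng(n)}\big).
\]
\end{lm}

\begin{proof}
Let $1\le p\le n/2$ be an integer and $m'=m-2p\ge n$. By \eqref{eq:rho}, $v_{m'}$ is subharmonic on a fixed strip, where $0\le v_{m'}\le Cn$. Its Fourier coefficients on $\T$ therefore satisfy $|\hat v_{m'}(k)|\le Cn/|k|$ for $k\neq0$ \cite[Chapter 4]{Bo}. Put
\[
\bar v(\theta)=p^{-2}\sum_{0\le l,l'<p}v_{m'}\big(\theta+(l+l')\om\big).
\]
Then
\[
\|\bar v-\Phi(m')\|_{L^2}^2\le Cn^2\sum_{k\ge1}k^{-2}\min\big\{1,\big(p\dist(k\om,\Z)\big)^{-4}\big\}.
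\]
Since $\om$ is of bounded type, the points $k\om$ with $2^i\le k<2^{i+1}$ are at distance at least $c2^{-i}$ from each other and from $0$ in $\T$. Their contribution to the sum is at most $C4^{-i}\min\{(2^i/p)^4,2^i/p\}$. Summing over $i$ gives $\|\bar v-\Phi(m')\|_{L^2}\le Cn/p$.

By \eqref{eq:super}, $\bar v\le v_m$. Also $\Phi(m)-\Phi(m')\le2pg(n)$. Therefore
\[
\|v_m-\Phi(m)\|_{L^1}=2\|(\Phi(m)-v_m)_+\|_{L^1}\le4pg(n)+Cn/p.
\]
Since $g$ is bounded, optimizing over $p$ gives the claim.
\end{proof}

\begin{lm}\label{lm:plucker}
For $n\ge2$,
\[
2\Phi(3n)-\Phi(2n)-\Phi(4n)\le C\big(1+\sqrt{ng(n)}\big).
\]
\end{lm}

\begin{proof}
Divide $[0,4n)$ into consecutive intervals $I_1,\dots,I_4$ of length $n$. There are six intervals $I$ that are unions of at least two of them. By Lemma~\ref{lm:conc}, there is $\theta\in\T$ at which all six satisfy
\[
\big|\log\rho_I-\Phi(|I|)\big|\le\Delta:=C\big(1+\sqrt{ng(n)}\big).
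\]
Since $\Phi(4n)\ge\Phi(3n)$, we may assume that $\Phi(3n)-\Phi(2n)\ge2\Delta+1$.

For $x,x'\in\R^2$, write $[x,x']$ for their determinant. Let $w_{ij}^2$ be the sum of $[x,x']^2$ over all rows $x$ of $R_{I_i}(\theta)$ and $x'$ of $R_{I_j}(\theta)$. Taking $\ell^2$ norms in the Pl\"ucker identity
\[
[x_1,x_3][x_2,x_4]=[x_1,x_2][x_3,x_4]+[x_1,x_4][x_2,x_3]
\]
gives $w_{13}w_{24}\le w_{12}w_{34}+w_{14}w_{23}$.

By the Cauchy-Binet formula, $\rho_I^2$ is the sum of $[x,x']^2$ over unordered pairs of rows of $R_I$. So $w_{ij}\le\rho_I$ whenever $i\neq j$ and $I\supset I_i\cup I_j$. It also follows that
\[
w_{13}^2\ge\rho^2_{I_1\cup I_2\cup I_3}-\rho^2_{I_1\cup I_2}-\rho^2_{I_2\cup I_3}\ge\tfrac12e^{2\Phi(3n)-2\Delta},
\]
and likewise for $w_{24}^2$. Hence $\frac12e^{2\Phi(3n)-2\Delta}\le2e^{\Phi(2n)+\Phi(4n)+2\Delta}$, which gives the claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:poly}]
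The left-hand side in Lemma~\ref{lm:plucker} equals $\sum_{x=2n}^{3n-1}\big(g(x)-g(x+n)\big)$. For even $n$, we keep only the terms with $x\le5n/2$ and find
\begin{equation}\label{eq:slope}
g(5n/2)-g(3n)\le C\big(n^{-1}+\sqrt{g(n)/n}\big).
\end{equation}
Let $n_0=n\ge20$ be even, and let $n_{i+1}$ be the largest even integer not exceeding $6n_i/5$. Then $n_{i+1}\ge1.1\,n_i$ and $g(5n_{i+1}/2)\ge g(3n_i)$. We sum \eqref{eq:slope} over the $n_i$, using $g(n_i)\le g(n)$ and $g\to0$. This gives
\[
3n\,g(3n)\le3n\,g(5n/2)\le C\big(1+\sqrt{ng(n)}\big).
\]
It follows that $ng(n)$ is bounded along $n=20\cdot3^j$, and hence for all $n$ by monotonicity. Thus $\Phi(n)\le C\log(n+1)$ and $s(n)\le e^{\Phi(n)}\le(n+1)^C$.

Since $\om$ is of bounded type, there is a denominator $q$ with $12bn\le q\le Cn$. By \eqref{eq:rho} and \eqref{eq:sS},
\[
\|T_{n-1}\|\le S(n)\le2s(n+q)\le Cn^C.\qedhere
\]
\end{proof}

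\section{Remarks on the Hypotheses}\label{sect:remark}

We first comment on the tail in Definition~\ref{defn:LR}. In \cite{DLLY}, anomalous bounds are stated with the factor $e^{-\mu(|x|-v|t|^\al)}$ and a fixed $\mu>0$. If such a bound holds with $\al<1$, then the integral in \eqref{eq:laplace} is $O(e^{-\mu n})$ for every $\eps>0$. This forces $L\ge\mu$ in the upper half-plane, and on $\R$ by upper semicontinuity. A fixed decay rate is therefore impossible as soon as $L$ has a zero. The same objection applies to the Fibonacci field, where $L$ vanishes on the spectrum. None of our arguments uses that form of the bound.

Some condition on the frequency is necessary. For frequencies that are very well approximated by rationals, the almost Mathieu operator has almost ballistic transport without absolutely continuous spectrum \cite{La,JZ}. We do not know whether $\mathcal F$ is the largest set on which Theorem~\ref{thm:1} holds, and we have proved the positivity of $\al_*$ at critical energies only for bounded type. The homotopy assumption in Theorem~\ref{thm:key} is also needed: the cocycle $T(\theta)=e^{2\pi\theta J}$ has acceleration one, while $\rho_n=n$ on $\T$.

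Finally, the dichotomy does not extend to general ergodic fields. The random dimer model, discussed at the end of \cite{DLLY}, has no absolutely continuous spectrum and yet has upper transport exponent one, because its transfer matrices are bounded at two isolated energies. Theorem~\ref{thm:key} shows that an analytic field with frequency in $\mathcal F$ has no isolated energies of this kind. If the transfer matrices at some $E\in\Sigma$ grow sufficiently slowly along even one orbit, then $E$ is subcritical and absolutely continuous spectrum is present.

\end{document}
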